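\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BS}{\mathbb S}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}
\newcommand{\CU}{\mathcal U}
\newcommand{\FB}{\mathfrak B}
\newcommand{\FC}{\mathfrak C}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ch}{Ch}

\begin{document}

\title[Block mapping class groups with self-similar local groups]{Block mapping class groups with blocks of any genus and self-similar local groups}
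\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Aramayona, Aroca, Cumplido, Skipper and Wu proved that a block mapping class group is of type $F_n$ exactly when its local group is, provided that the blocks have genus at most one. We remove the restriction on the genus and prove the same equivalence for type $FP_n$ over any commutative ring.

More generally, we allow an arbitrary self-similar local group. The resulting group has the same finiteness properties as its quotient by the compactly supported mapping classes, which is a group of R\"over--Nekrashevych type. For finite-state local groups we characterize these properties in terms of the local group alone. As a consequence, the R\"over--Nekrashevych group of every contracting self-similar group is of type $F_\infty$, as conjectured by Nekrashevych.
\end{abstract}

\maketitle

\section{Introduction}

Asymptotic mapping class groups, which go back to Funar--Kapoudjian \cite{FK04}, are subgroups of big mapping class groups that surject onto Higman--Thompson groups. The kernel is the infinitely generated group of compactly supported mapping classes, and yet the extension tends to have strong finiteness properties.

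Let $O$ be a compact orientable surface, $Y$ a closed orientable surface, $d\ge2$ and $r\ge1$. The \emph{Cantor surface} $\CC=\CC_{d,r}(O,Y)$ is obtained by attaching to $O$ a forest of $r$ infinite $d$-ary trees of \emph{blocks}, each a copy of $Y$ with $d+1$ holes. When $Y$ is a sphere or a torus, Aramayona--Bux--Flechsig--Petrosyan--Wu \cite{ABF} showed that the asymptotic mapping class group of $\CC$ is of type $F_\infty$. Aramayona--Aroca--Cumplido--Skipper--Wu \cite{AAC} introduced the larger \emph{block mapping class group} $\FB_{d,r}(H)$, where $H$ is a group of mapping classes of the block. Near each end, its elements act on all blocks by one and the same element of $H$. Their main theorem says that, for $Y$ a sphere or a torus, $\FB_{d,r}(H)$ is of type $F_n$ if and only if $H$ is.

For braided Thompson groups the analogous theorem is due to Skipper--Wu \cite{SW}. In that setting Skipper--Zaremsky \cite{SZ2} allowed self-similar local groups. They proved that type $F_n$ still passes from the local group to the global one, showed that the converse fails, and asked how the finiteness properties of the braided group relate to those of its Thompson-like quotient.

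In this paper $Y$ has any genus, and the action may vary from block to block. We describe the groups briefly; details are in Sections \ref{sec:cantor} and \ref{sec:RN}. A block-permuting mapping class $g$ of one tree of blocks has a \emph{state} $g|_w$ at each vertex $w$ of the tree, namely its restriction to the subtree below $w$. A group $G$ of such classes is \emph{self-similar} if it contains the states of its elements. Let $\FB(G)<\Map(\CC)$ consist of the classes that act like an element of $G$ near each end. There is an exact sequence
\[
1\to\Map_c(\CC)\to\FB(G)\to V_{d,r}(\bar G)\to1,
\]
where $\bar G$ is $G$ modulo its compactly supported elements and $V_{d,r}(\bar G)$ is the associated R\"over--Nekrashevych group. Throughout, $R$ is a nonzero commutative ring. Our main result is:

\begin{thm}\label{thm:main}
For all $O,Y,d,r$, every self-similar group $G$ and every $n\ge1$, the group $\FB(G)$ is of type $F_n$ (resp.\ $FP_n(R)$) if and only if $V_{d,r}(\bar G)$ is.
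\end{thm}

The group $V_{d,r}(G)$ is defined for any group $G$ with an injective wreath recursion, for instance a self-similar group of tree automorphisms. We determine its finiteness properties when $G$ is \emph{finite-state}, meaning that each element has finitely many states. Call $S\subset G$ \emph{closed} if it is finite, contains $1$, and contains the inverses and the states of its elements. The Rips complex $E_S$ has a $p$-cell for each tuple $(g_0,\dots,g_p)$ with all $g_i^{-1}g_j\in S$. The formula $\rho_w(g)=g|_{g^{-1}(w)}$ defines a self-map of $E_S$.

\begin{thm}\label{thm:fs}
Let $G$ be a finite-state group with an injective wreath recursion. Then $V_{d,r}(G)$ is of type $FP_n(R)$ if and only if every closed set $S$ lies in a closed set $S'$ with the following property:
\begin{itemize}
\item[$(*)$] for each reduced $R$-cycle $z$ of degree less than $n$ in $E_S$, the cycle $\rho_w(z)$ bounds in $E_{S'}$ for all sufficiently long words $w$.
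\end{itemize}
It is finitely presented if and only if the same holds with maps $\BS^0\to E_S$ and $\BS^1\to E_S$ in place of cycles, and ``is null-homotopic'' in place of ``bounds''.
\end{thm}

\noindent{\bf Applications.} For the groups of \cite{AAC} every $\rho_w$ is the identity, and $(*)$ becomes Brown's criterion for the local group. This gives the following extension of \cite[Theorem 1.1]{AAC}.

\begin{cor}\label{cor:block}
Let $Y$ have any genus. Then $\FB_{d,r}(H)$ is of type $F_n$ (resp.\ $FP_n(R)$) if and only if $H$ is. In particular, the asymptotic mapping class group of every Cantor surface is of type $F_\infty$.
\end{cor}

At the other extreme, $G$ is \emph{contracting} if there is a finite set that contains, for each $g\in G$, the states $g|_w$ at all sufficiently long $w$. Nekrashevych \cite{Ne18} proved that the R\"over--Nekrashevych groups of contracting groups are finitely presented, and conjectured that they are of type $F_\infty$; see the introduction of \cite{BHM}. Type $F_\infty$ was known for the Grigorchuk group \cite{BM}, for \v Suni\'c groups \cite{SZ1} and for bounded automata groups \cite{BHM}.

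\begin{cor}\label{cor:contr}
If $G$ is contracting, with injective wreath recursion, then $V_{d,r}(G)$ is of type $F_\infty$. Hence $\FB(G)$ is of type $F_\infty$ whenever $\bar G$ is contracting.
\end{cor}

\noindent{\bf On the proofs.} As in \cite{ABF,AAC}, we use the poset of Brown and Stein \cite{Br,St}, and compare descending links with complexes of subsurfaces through the complete joins of Hatcher--Wahl \cite{HW}. Blocks of higher genus are reduced to genus zero and one by link arguments of the kind used in \cite{HV}. Since the vertex stabilizers may have no finiteness properties, we place over each vertex a product of copies of a finite \emph{model} of $G$, and show that the Morse theory survives. For contracting groups, Rips complexes with the maps $\rho_w$ appear in Nekrashevych's models of limit spaces \cite{Ne14}.

Theorem \ref{thm:main} requires a further step: finiteness properties of the global group force finite models to exist. We prove this by tracking the depth at which two ends separate. The argument is in the spirit of the splitting theorem of Bieri--Strebel \cite{BS}, and may be compared with the quasi-retractions of \cite{SWZ,AAC}, which track one end.

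\section{Preliminaries}

\subsection{Surfaces} Surfaces are connected and oriented, and homeomorphisms preserve the orientation. We write $\Map(W)$ for the mapping class group of $W$ relative to its boundary, and $\Map_c(W)$ for the compactly supported subgroup. If $W$ is compact then $\Map(W)$ is of type $F_\infty$; see \cite[Section 2]{ABF}. We freely use the standard facts on cutting along essential curves \cite[Sections 1.2, 1.3 and 3.6]{FM}. In particular, isotopic homeomorphisms that carry an essential subsurface to the same subsurface have isotopic restrictions to it, where the isotopy may rotate the boundary.

\subsection{Finiteness properties} Types $F_1$ and $FP_1(R)$ both mean finite generation. For $n\ge2$, type $F_n$ means finitely presented and of type $FP_n(\BZ)$. A group has one of these properties if and only if its quotient by a normal subgroup of type $F_\infty$ does \cite{Bi,Ge}.

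Chain complexes are non-negatively graded, and unadorned tensor products are over $R$. A complex $D$ of $R\Gamma$-modules has \emph{finite type} if it is quasi-isomorphic to a complex of finitely generated projective modules. This holds if every $D_i$ is of type $FP_\infty$. It also holds if, for each $n$, some complex of finite type maps to $D$ inducing isomorphisms on homology in degrees at most $n$.

\begin{lem}\label{lem:schanuel}
Let $D$ have finite type and an augmentation onto $R$, and suppose $\tilde H_j(D)=0$ for $j<i$. Then $\Gamma$ is of type $FP_{i+1}(R)$ if and only if the $R\Gamma$-module $\tilde H_i(D)$ is finitely generated. If $\Gamma$ is of type $FP_{i+2}(R)$, this module is finitely presented.
\end{lem}

\begin{proof}
We may take all $D_j$ finitely generated and projective. By Schanuel's lemma, $\Gamma$ is of type $FP_{i+1}(R)$ (resp.\ $FP_{i+2}(R)$) exactly when the module of reduced $i$-cycles is finitely generated (resp.\ presented). The boundaries form a finitely generated submodule of it.
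\end{proof}

\subsection{Connectivity} Every space is $(-2)$-connected, and $(-1)$-connected means non-empty. If $\sigma$ is a $p$-simplex and $L$ is $k$-connected, then
\begin{equation}\label{eq:join}
\text{the pair }(\sigma*L,\ \partial\sigma*L)\text{ is $(p+k+1)$-connected.}
\end{equation}
A \emph{complete join} over a simplicial complex $L$ is obtained by replacing each vertex by a non-empty set, and each simplex by the join of the corresponding sets. By \cite[Proposition 3.5]{HW} it is $n$-connected if $L$ is $n$-connected and the link of each $p$-simplex of $L$ is $(n-p-1)$-connected.

The homotopy colimit of a functor $F$ from a poset to CW-complexes is glued from the spaces $\Delta^p\times F(x_0)$, one for each chain $x_0<\dots<x_p$, and similarly for chain complexes. If the poset is directed, its homology and homotopy groups are the direct limits of those of the $F(x)$. By the cofinality theorem \cite{BK}, restricting to a subposet $P$ does not change the homotopy type if every set $\{z\in P: z\ge y\}$ has a least element.

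\section{Cantor surfaces and self-similar local groups}\label{sec:cantor}

Let $X=\{1,\dots,d\}$, and let $X^*$ be the tree of words in $X$. Let $Y^d$ be $Y$ minus $d+1$ open discs, with one top boundary circle and $d$ numbered lower ones. Take a copy $B_w$ of $Y^d$ for each $w\in X^*$, and glue the top of $B_{wj}$ to the $j$-th lower circle of $B_w$ by a map depending only on $j$. Call the result $T$. Let $\iota_w\colon T\to T$ be the embedding that identifies each $B_{w'}$ with $B_{ww'}$.

The Cantor surface $\CC$ is obtained by removing $r$ open discs from $O$ and gluing in $r$ copies of $T$. Its space of ends is $\FC=\{1,\dots,r\}\times X^{\mathbb N}$. An \emph{address} is a string $u=iw$ with $1\le i\le r$ and $w\in X^*$; its \emph{depth} is $|u|=|w|$. It determines an embedding $\iota_u\colon T\to\CC$. We refer to the image, and also to its set of ends, as the \emph{cone} of $u$.

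A \emph{basis} is a finite set of addresses whose cones partition $\FC$. Removing these cones from $\CC$ leaves a compact \emph{suited} subsurface. If that subsurface has $k$ blocks, the basis has $r+k(d-1)$ elements. Thus bases of equal size give homeomorphic suited subsurfaces.

Let $\CA$ be the group of isotopy classes of homeomorphisms of $T$ that permute the blocks. Here neither homeomorphisms nor isotopies need fix $\partial T$ pointwise. Each $g\in\CA$ acts on $X^*$, and has \emph{states} $g|_w\in\CA$ defined by $g\iota_w=\iota_{g(w)}\,g|_w$. All equalities of embeddings are meant up to isotopy.

\begin{defn}
A subgroup $G<\CA$ is \emph{self-similar} if it contains all states of its elements. The group $\FB(G)$ consists of those $f\in\Map(\CC)$ for which there are a bijection $u\mapsto f(u)$ between two bases, and \emph{labels} $f|_u\in G$, such that $f\iota_u=\iota_{f(u)}\,f|_u$ for every $u$ in the first basis.
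\end{defn}

The group $\FB(1)$ is the asymptotic mapping class group of \cite{ABF}. It contains $\Map_c(\CC)$.

\begin{example}\label{ex:H}
As in \cite{AAC}, let $H$ be a group of mapping classes of $Y^d$ that fix the top circle and permute the parametrized lower circles. Letting $h\in H$ act on all blocks at once gives a homomorphism $H\to\CA$. Its image $G$ satisfies $g|_w=g$ for all $g$ and $w$. We have $\FB(G)=\FB_{d,r}(H)$, since a twist about the boundary of a cone can be absorbed in the suited subsurface. An element of the kernel of $H\to G$ becomes trivial on the top block once the boundary may rotate, so it is a product of boundary twists. Hence the kernel is finitely generated abelian.
\end{example}

\section{The relation with R\"over--Nekrashevych groups}\label{sec:RN}

A \emph{wreath recursion} on a group $G$ is a homomorphism $\phi\colon G\to G\wr\Sym(X)$. Equivalently, it is an action on $X$ together with states $g|_j\in G$ such that $(gg')|_j=g|_{g'(j)}\,g'|_j$. Iteration gives an action on $X^*$, states $g|_w$, and homomorphisms $\phi^k\colon G\to G\wr\Sym(X^k)$. Put
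\[
K=\bigcup_k\ker\phi^k,\qquad \bar G=G/K.
\]
The states of elements of $K$ lie in $K$, and $\phi$ induces an injective recursion on $\bar G$.

Suppose that $\phi$ is injective. A \emph{table} is a bijection $u\mapsto q(u)$ between two bases, with labels $q|_u\in G$. It may be expanded at $u$ by replacing $u$ with the addresses $uj$, where $q(uj)=q(u)\,q|_u(j)$ and $q|_{uj}=(q|_u)|_j$. Tables modulo expansion form the group $V(G)=V_{d,r}(G)$. By injectivity, $q(u)$ and $q|_u$ do not depend on the choice of a table for $q$ containing $u$, and we write $q\iota_u=\iota_{q(u)}\,q|_u$. If $G$ acts faithfully on $X^*$, this is the group of \cite{Ne04}; for the general case compare \cite{WWZZ}. The group $V=V(1)$ is the Higman--Thompson group.

\begin{prop}\label{prop:ses}
If $G<\CA$ is self-similar, then $\FB(G)/\Map_c(\CC)\cong V(\bar G)$.
\end{prop}

\begin{proof}
Recording the table of an element gives a homomorphism $\FB(G)\to V(\bar G)$. It is onto because every bijection between two bases is induced by a homeomorphism of the suited subsurfaces. An element is in the kernel exactly when it preserves all sufficiently deep cones with trivial labels, that is, when it has compact support.
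\end{proof}

Absorbing one block into $O$ replaces $r$ by $r+d-1$ and changes neither $\FB(G)$ nor $V(G)$. \emph{We assume from now on that $r\ge3$.} Then the boundary curves of the cones are essential and pairwise non-isotopic.

\section{The Stein poset and its descending links}

In this section and the next, $\Gamma$ is either $\FB(G)$, with $G<\CA$ self-similar, or $V(G)$, with $\phi$ injective.

\subsection{The poset} A \emph{chart} is an expression $f\iota_u$ with $f\in\Gamma$, where $f\iota_u=f'\iota_{u'}$ if $(f'^{-1}f)\iota_u=\iota_{u'}$. For $\FB(G)$ it is an isotopy class of embeddings $T\to\CC$. In both cases it induces an embedding $X^{\mathbb N}\to\FC$. The group $\Gamma$ acts transitively on the set $\Ch$ of charts. Precomposition gives a free right action of $G$ and operations $c\mapsto c\iota_w$, with
\[
cg\,\iota_w=c\,\iota_{g(w)}\,g|_w .
\]
A \emph{leaf} is an orbit $cG$. Its $d$ \emph{children} are the leaves $c\iota_jG$.

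Let $\CS$ be the set of all \emph{vertices} $x=\{f\iota_uG:u\in U\}$, with $f\in\Gamma$ and $U$ a basis. If $|x|=r+k(d-1)$, we say that $x$ has \emph{height} $k$. \emph{Splitting} a leaf of a vertex, that is, replacing it by its children, gives another vertex. Write $x\le y$ if $y$ arises from $x$ by repeated splitting. The forest of splittings is then unique, since the descendants of the leaves of $x$ have distinct sets of ends.

\begin{lem}\label{lem:poset}
The poset $\CS$ is directed, and the vertices $\{\iota_uG:|u|=k\}$, $k\ge0$, form a cofinal sequence. The group $\Gamma$ is transitive on the vertices of each height. The stabilizer of $x$ surjects onto $G\wr\Sym(x)$ with kernel of type $F_\infty$.
\end{lem}

\begin{proof}
Splitting until $U$ is the domain of a table for $f$ turns $\{f\iota_uG\}$ into $\{\iota_{f(u)}G\}$, which proves the first claim. Transitivity and surjectivity hold because every table is realized in $\Gamma$. The kernel is trivial for $V(G)$. For $\FB(G)$ it is conjugate to $\Map(Z)$ for a suited subsurface $Z$.
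\end{proof}

\subsection{Block complexes of any genus} Let $W$ be a compact surface and $A$ a set of its boundary circles. A \emph{$(\gamma,e)$-piece on $A$} is an isotopy class of subsurfaces of genus $\gamma$ bounded by $e$ circles of $A$ and one essential curve. The simplices of $\CP_{\gamma,e}(W,A)$ are the sets of disjoint $(\gamma,e)$-pieces on $A$. We write $W-\sigma$ for the surface left after cutting off a set $\sigma$ of disjoint pieces.

\begin{prop}\label{prop:pieces}
For all $\gamma\ge0$, $e\ge2$ and $n$ there is an $m$ such that $\CP_{\gamma,e}(W,A)$ is $n$-connected whenever $|A|\ge m$ and $W$ has genus at least $\gamma m$.
\end{prop}

\begin{proof}
Two cases are known. For $\gamma=0$, capping the circles of $A$ by marked discs gives the disc complex of \cite{SW}, which is $(\lfloor\frac{|A|+1}{2e-1}\rfloor-2)$-connected. For $\gamma=1$ the statement is proved in \cite{ABF}, with $m$ linear in $n$; it is restated in \cite[Section 6]{AAC}.

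Let $\gamma\ge2$. We use induction on $n$, the case $n=-1$ being clear. If $W'$ is obtained from $W$ by cutting off pieces, put $\CP(W')=\CP_{\gamma,e}(W',A\cap\partial W')$, a subcomplex of $\CP(W)$. Call $W'$ \emph{negligible} if every map $\BS^n\to\CP(W')$ is null-homotopic in $\CP(W)$. We must show that $W$ is negligible.

Let $\CU(W')$ denote either $\CP_{1,e}(W',A\cap\partial W')$, or $\CP_{0,\gamma}(W',A')$ for a set $A'$ of boundary circles of $W'$ disjoint from $A$.

\smallskip
\noindent\emph{Claim.} There is $m_0=m_0(\gamma,e,n)$ with the following property. Suppose that the genus of $W'$, the number $|A\cap\partial W'|$ and, in the second case, $|A'|$ are at least $m_0$. If $W'-a$ is negligible for every vertex $a$ of $\CU(W')$, then $W'$ is negligible.
\smallskip

Let $\CM$ be the complex of disjoint collections of vertices of $\CP(W')$ and $\CU(W')$. It is built from $\CU(W')$ by attaching $\sigma*\CU(W'-\sigma)$ along $\partial\sigma*\CU(W'-\sigma)$, for the simplices $\sigma$ of $\CP(W')$ in order of dimension. For large $m_0$, the known cases show that $\CU(W')$ is $n$-connected, as is $\CU(W'-\sigma)$ when $\dim\sigma\le n$. By \eqref{eq:join}, $\CM$ is $n$-connected.

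Let $\CM_1\subset\CM$ be the union of $\CP(W')$ and the cones $a*\CP(W'-a)$. Then $\CM$ is built from $\CM_1$ by attaching $\tau*\CP(W'-\tau)$ along $\partial\tau*\CP(W'-\tau)$, for the simplices $\tau$ of $\CU(W')$ of positive dimension. By induction, $\CP(W'-\tau)$ is $(n-1)$-connected when $\dim\tau\le n+1$ and $m_0$ is large. By \eqref{eq:join} the pair $(\CM,\CM_1)$ is $(n+1)$-connected, so $\CM_1$ is $n$-connected.

The $n$-skeleton of $\CP(W'-a)$ is homotopy equivalent to a wedge of $n$-spheres, and so it is null-homotopic in $\CP(W)$. Hence the inclusion $\CP(W')\to\CP(W)$ extends over the $(n+1)$-skeleton of $\CM_1$. This proves the claim.

Now let $W'$ be obtained from $W$ by cutting off any $m_0$ disjoint $(1,e)$-pieces on $A$, and let $A'$ be the set of new boundary circles. Take $m$ so large that the genus of $W'$ and $|A\cap\partial W'|$ are at least $m_0$. If $a$ is a $(0,\gamma)$-piece on $A'$, its union with the $\gamma$ adjacent removed pieces contains a $(\gamma,e)$-piece on $A$. The star of that piece contains $\CP(W'-a)$, so $W'-a$ is negligible. By the second case of the claim, $W'$ is negligible. The first case of the claim, and downward induction on the number of removed $(1,e)$-pieces, show that $W$ is negligible.
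\end{proof}

\subsection{Descending links} A \emph{merging} of a vertex $x$ is a set $\sigma$ of leaves of some vertex $x/\sigma$ such that splitting each of them once gives $x$. Subsets of mergings are mergings, and $x/\sigma$ is determined by $x$ and $\sigma$.

Let $A\subset x$, and choose a chart in each leaf of $A$. Define a simplicial complex $\CL(x,A)$ as follows. Its simplices are the sets $\{c_0,\dots,c_p\}$ of charts such that the leaves $c_iG$ are distinct and form a merging of $x$, and every $c_i\iota_j$ is one of the chosen charts.

\begin{lem}\label{lem:link}
For each $n$, the complex $\CL(x,A)$ is $n$-connected once $|A|$ is large enough, independently of $x$ and of the chosen charts.
\end{lem}

\begin{proof}
After translating by $\Gamma$, we may assume that $x=\{\iota_uG:u\in U\}$ and that the chosen charts are among the $\iota_u$. The height $k$ of $x$ is large when $|A|$ is, so only simplices of dimension less than $k$ matter.

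For $V(G)$, a chart $c$ is determined by the $c\iota_j$. So in these dimensions $\CL(x,A)$ is the complex of disjoint ordered $d$-tuples in $A$, whose connectivity tends to infinity with $|A|$ by \cite[Section 4]{Br}.

For $\FB(G)$, let $Z$ be the suited subsurface of $U$ and $\gamma$ the genus of $Y$. A vertex of $\CL(x,A)$ is represented by an embedding that maps the top block of $T$ onto a $(\gamma,d)$-piece of $Z$ on $A$, and is given by chosen charts below that block. This defines a simplicial map $\CL(x,A)\to\CP_{\gamma,d}(Z,A)$, injective on simplices.

Conversely, take $p\le k$ disjoint pieces and any embedding of this kind for each. The complement of the pieces in $Z$ has the genus and the number of boundary circles of a suited subsurface $Z'$ with $k-p$ blocks. Choose a homeomorphism from $Z'$ to this complement that fixes $\partial O$, and extend it by the $p$ embeddings and the remaining $\iota_u$. The result lies in $\FB(1)$, so the embeddings span a simplex. Thus, in dimensions less than $k$, the complex $\CL(x,A)$ agrees with a complete join over $\CP_{\gamma,d}(Z,A)$.

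The genus of $Z$ is at least $\gamma k$, and links in $\CP_{\gamma,d}(Z,A)$ are complexes of the same kind. Proposition \ref{prop:pieces} now finishes the proof.
\end{proof}

\section{Models and discrete Morse theory}

The group $G\wr\Sym(X)$ acts on the $d$-th power of a $G$-space and, with the usual signs, on the $d$-th tensor power of a complex of $RG$-modules. Products of CW-complexes carry the CW topology.

\begin{defn}
An \emph{algebraic model} of $G$ is a complex $C$ of free $RG$-modules with $C_0=RG$, augmented by the usual map $RG\to R$, together with a $\phi$-equivariant chain map $\theta\colon C\to C^{\otimes d}$ such that $\theta(1)=1^{\otimes d}$.

A \emph{cellular model} is a free $G$-CW-complex $E$ with $0$-skeleton $G$, together with a $\phi$-equivariant cellular map $\theta\colon E\to E^d$ such that $\theta(1)=(1,\dots,1)$.

A model is \emph{finite} if it has finitely many generators, or orbits of cells, in each degree.
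\end{defn}

For a vertex $x$ put
\[
C(x)=\bigotimes_{\ell\in x}\big(R[\ell]\otimes_{RG}C\big),\qquad E(x)=\prod_{\ell\in x}\big(\ell\times_GE\big).
\]
When a leaf $cG$ is split, we apply $\theta$ to its factor, using the charts $c$ and $c\iota_1,\dots,c\iota_d$ as coordinates. By equivariance this does not depend on $c$. In degree zero it sends a chart $c$ to $(c\iota_1,\dots,c\iota_d)$.

We obtain $\Gamma$-equivariant functors on $\CS$. Let $E^\infty$ be the homotopy colimit of the $E(x)$. Let
\[
C^\infty=\varinjlim_x C(x)=\varinjlim_k C^{\otimes rd^k},
\]
which is quasi-isomorphic to the homotopy colimit of the $C(x)$. If $E^\infty$ is connected, the fundamental group $\Gamma_E$ of its Borel construction is an extension
\begin{equation}\label{eq:borel}
1\to\pi_1(E^\infty)\to\Gamma_E\to\Gamma\to1 .
\end{equation}

\begin{thm}\label{thm:morse}
If $C$ is a finite algebraic model, then $C^\infty$ has finite type over $R\Gamma$. If $E$ is a finite cellular model and $E^\infty$ is connected, then $\Gamma_E$ is finitely presented.
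\end{thm}

\begin{proof}
We treat both cases together. In the algebraic case, fix an $RG$-basis of $C$ containing $1\in C_0$, and call the $G$-translates of its elements cells. Let $J_k$ be the homotopy colimit over the vertices of height at most $k$.

Above a given vertex there are finitely many vertices of height at most $k$. By Lemma \ref{lem:poset} there are therefore finitely many orbits of chains $x_0<\dots<x_p$ of such vertices, and the stabilizer of a chain has finite index in that of $x_0$. The group $G\wr\Sym(x_0)$ acts on the product cells over $x_0$ with finite stabilizers and finitely many orbits in each degree. So $J_k$ has finitely many $\Gamma$-orbits of cells in each degree, with stabilizers of type $F_\infty$. In the algebraic case $J_k$ thus has finite type. In the cellular case its Borel construction is homotopy equivalent to a complex with finite skeleta.

It remains to show that, for each $n$ and all large $k$, the pair $(J_k,J_{k-1})$ is $n$-connected. In the algebraic case this means that its homology vanishes in degrees at most $n$.

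To obtain $J_k$ we attach, for each $x$ of height $k$, the homotopy colimit over $\{y\le x\}$ along that over $\{y<x\}$. Given $y<x$, the vertices $x/\sigma\ge y$ with $\sigma\ne\emptyset$ have a least element: undo those splittings from $y$ to $x$ whose children all lie in $x$. By cofinality we may restrict to the vertices $x/\sigma$.

The nerve of $\{x/\sigma\}$ is a union of cubes $[0,1]^\sigma$ with $x$ at the origin. The part below $x$ consists of the faces on which some coordinate equals $1$. So the relative cells are the products $(0,1)^\sigma\times e$, where $\sigma$ is a possibly empty merging and $e$ is a product cell over $x/\sigma$. The face on which the coordinate $\ell\in\sigma$ vanishes is attached by splitting $\ell$.

Call a leaf of $x/\sigma$ \emph{active} if its factor in $e$ has positive degree. Let $q=\dim e$, and let $\tau\subset\sigma$ be the set of active leaves in $\sigma$. There are at most $q$ active leaves. Filter the relative cells by $(q,|\tau|)$ in lexicographic order. Taking the boundary of $e$ lowers this pair, and so does splitting a leaf of $\tau$. Splitting a leaf of $\sigma\setminus\tau$ preserves the following data:
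\begin{itemize}
\item the set $\tau$, the set of all active leaves, and the cells over the active leaves;
\item the charts that $e$ induces on the set $A$ of remaining leaves of $x/\tau$.
\end{itemize}
The cells with given data correspond to the simplices of $\CL=\CL(x/\tau,A)$, including the empty one, by recording the charts over $\sigma\setminus\tau$. Each step of the filtration therefore attaches copies of the product of pairs
\[
(D^{q+|\tau|},\partial D^{q+|\tau|})\times(\operatorname{Cone}\CL,\CL).
\]
In the algebraic case, the corresponding subquotient is a direct sum of shifted augmented chain complexes of such $\CL$.

If $q>n$, no cell of degree at most $n$ is added. If $q\le n$, then $|A|\ge|x|-dn$, so $\CL$ is $n$-connected for large $k$ by Lemma \ref{lem:link}. In both cases the step is $n$-connected.
\end{proof}

Taking $G=1$ and the one-point model shows that $\FB(1)$ and $V$ are of type $F_\infty$. We will also need the following consequence.

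\begin{cor}\label{cor:both}
Let $G<\CA$ be self-similar, and let $C$ be a finite algebraic model of $G$. Then $\FB(G)$ acts on $C^\infty$ through $V(\bar G)$, and $C^\infty$ has finite type over both groups.
\end{cor}

\begin{proof}
The complex $\bar C=R\bar G\otimes_{RG}C$ is a finite model of $\bar G$. The kernel of $C\to\bar C$ is spanned by elements $(g-1)a$ with $g\in K$, and each of these is killed by an iterate of $\theta$. So the equivariant map $C^\infty\to\bar C^\infty$ is an isomorphism. Apply Theorem \ref{thm:morse} to $C$ and to $\bar C$.
\end{proof}

\section{Brown's criterion for finite-state groups}

\begin{proof}[Proof of Theorem \ref{thm:fs}]
Put $Q=V(G)$. Let $E_G$ have a $p$-cell for every $(p+1)$-tuple in $G$. For non-empty $F\subset G$, the subcomplex $\Delta(F)$ of tuples in $F$ is contractible. Since $G$ is finite-state, $E_G$ is the directed union of the $E_S$ with $S$ closed. We have $\rho_{ww'}=\rho_{w'}\rho_w$ and
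\begin{equation}\label{eq:rho}
\rho_w(g)^{-1}\rho_w(g')=(g^{-1}g')|_{g'^{-1}(w)},
\end{equation}
so $\rho_w$ preserves $E_S$.

The map $(\rho_1,\dots,\rho_d)\colon E_G\to E_G^d$ is $\phi$-equivariant. Homotope it equivariantly to a cellular map $\theta$, keeping the cell with vertex set $F$ inside $\prod_j\Delta(\rho_jF)$. The $E_S$ become compatible finite cellular models. The homology and homotopy groups of $E_S^\infty$ are the direct limits of those of the products $E_S^{rd^k}$, under the maps given by the $\rho_j$. They become trivial in the limit over $S$.

We first follow the proof of Brown's criterion \cite[Theorem 2.2]{Br}. By Theorem \ref{thm:morse} the chain complex of $E^\infty_S$ has finite type. Hence, for every set $I$,
\[
H_i\Big(Q;\prod_IRQ\Big)=\varinjlim_S\prod_IH_i(E_S^\infty;R).
\]
By the Bieri--Eckmann criterion \cite{Bi}, $Q$ is of type $FP_n(R)$ exactly when, for all $I$, the natural map from this group to $\prod_IH_i(Q;RQ)$ is bijective for $i<n$. By \cite[Lemma 2.1]{Br}, this is equivalent to:
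\begin{itemize}
\item[$(**)$] every $S$ lies in some $S'$ such that $\tilde H_i(E_S^\infty;R)\to\tilde H_i(E_{S'}^\infty;R)$ is zero for all $i<n$.
\end{itemize}
Assume $(**)$, and place a reduced cycle $z$ of degree less than $n$ in the first factor of $E_S^r$. It bounds in some $E_{S'}^{rd^k}$. Projecting to the factors shows that $\rho_w(z)$ bounds in $E_{S'}$ for $|w|=k$, and hence for $|w|\ge k$.

Conversely, choose $S=S_0\subset\dots\subset S_n$ with each consecutive pair satisfying $(*)$, and let $L\subset E_S$ be a finite subcomplex. Let $\epsilon$ be the chain map that sends every $0$-cell to $1$ and vanishes in positive degrees. For all $w$ of some common length, we construct a chain homotopy $s_w$ from $\rho_w|_L$ to $\epsilon$ in degrees less than $n$, with values in $E_{S_n}$. Suppose it is defined below degree $i$, with values in $E_{S_i}$. The finitely many chains $\rho_we-\epsilon e-s_w\partial e$, for $e$ an $i$-cell of $L$, are reduced cycles in $E_{S_i}$. For all sufficiently long $w'$ their images under $\rho_{w'}$ bound in $E_{S_{i+1}}$. So $s_{ww'}=\rho_{w'}s_w$ extends to degree $i$.

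It follows that any product of these maps $\rho_w\colon L\to E_{S_n}$ is zero on reduced homology in degrees less than $n$. Every cycle in a power of $E_S$ lies in a power of some $L$, and its image under a long enough transition map factors through such a product. So $(**)$ holds with $S'=S_n$.

We turn to finite presentability. Homotopy groups commute with products, so the stated condition says that every $S$ lies in some $S'$ such that $E_S^\infty\to E_{S'}^\infty$ is trivial on $\pi_0$ and $\pi_1$. The condition on $\pi_0$ is the case $n=1$ above, so we may assume it. These maps are onto on $\pi_0$, so $E_S^\infty$ is connected for all large $S$, and the groups $Q_{E_S}$ of \eqref{eq:borel} are finitely presented.

If $Q$ is finitely presented, then $\pi_1(E_S^\infty)$ is finitely normally generated in $Q_{E_S}$, and so it dies in some $E_{S'}^\infty$. Conversely, if it dies there, then $Q_{E_S}\to Q_{E_{S'}}$ factors through $Q$. Thus $Q$ is a retract of $Q_{E_{S'}}$, and is finitely presented.
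\end{proof}

We now deduce the corollaries, using Theorem \ref{thm:main}. Its proof in the next section does not depend on this one.

\begin{proof}[Proof of Corollary \ref{cor:block}]
Let $G$ be as in Example \ref{ex:H}. It has the same finiteness properties as $H$. Moreover $G=\bar G$ is finite-state and every $\rho_w$ is the identity. The conditions of Theorem \ref{thm:fs} are then Brown's criteria \cite[Theorems 2.2 and 3.2]{Br} for $G$ to be of type $FP_n(R)$, or finitely presented, applied to the filtration $\{E_S\}$ of $E_G$. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:contr}]
A contracting group is finite-state. Let $S'\supset S$ be closed and contain the finite set in the definition of contraction. If $F\subset G$ is finite, then by \eqref{eq:rho} the contractible complex $\Delta(\rho_wF)$ lies in $E_{S'}$ for all sufficiently long $w$. So all conditions of Theorem \ref{thm:fs} hold. The second statement follows from Theorem \ref{thm:main}.
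\end{proof}

\section{From global to local}

For a general self-similar group, an element may have infinitely many states, and Rips complexes need not be models. In this section we construct finite models from the finiteness properties of the global group. In the next two lemmas $\phi$ is injective and $Q=V(G)$.

\subsection{Finite generation of the local group}

\begin{lem}\label{lem:fg}
If $Q$ is of type $FP_2(R)$, then $Q=V(G_1)$ for a finitely generated self-similar subgroup $G_1<G$.
\end{lem}

\begin{proof}
A \emph{frame} is a tuple $\mathbf u=(u_1,\dots,u_r)$ of addresses whose cones are disjoint and do not cover $\FC$. It gives a homomorphism $j_{\mathbf u}\colon Q\to Q$: in a table, replace each initial letter $i$ by $u_i$, and extend by the identity. The group $V$ is transitive on frames, so the maps $j_{\mathbf u}$ are conjugate under $V$. Fix one frame, with homomorphism $j$, and let $\Omega\subset\FC$ be the union of its cones.

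Let $\Sigma_0$ be a finite symmetric generating set of $Q$ that contains a generating set of $V$. As $Q$ is of type $FP_2(R)$, there is a ball $\Sigma\supset\Sigma_0\cup j(\Sigma_0)$ in $Q$ such that the Rips complex of $Q$ with respect to $\Sigma$ has $H_1(\,\cdot\,;R)=0$. Choose $t_0\ge1$ such that:
\begin{itemize}
\item every $s\in\Sigma$ has a table whose addresses, on both sides, have depth at most $t_0$;
\item $s|_u=1$ for $s\in\Sigma\cap V$ and $|u|\ge t_0$;
\item $\Omega$ is a union of cones of depth $t_0$.
\end{itemize}
Let $G_1$ be generated by the labels $s|_u$ with $s\in\Sigma$ and $t_0\le|u|<2t_0$. We show that it contains $s|_u$ for all $|u|\ge2t_0$ as well. Then $G_1$ is self-similar and $\Sigma\subset V(G_1)$, as required.

Let $\xi\ne\eta$ be ends. For $q\in Q$, let $u(q)$ be the address of the smallest cone containing $q^{-1}\xi$ and $q^{-1}\eta$. Put $t(q)=|u(q)|$ and $c(q)=q\iota_{u(q)}$. If there is no such cone, put $t(q)=-1$. If $s\in\Sigma$ and $t(qs)\ge t_0$, then $s$ carries $u(qs)$ to $u(q)$, so
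\begin{equation}\label{eq:step}
c(qs)=c(q)\,s|_{u(qs)},\qquad t(q)\ge t(qs)-t_0 .
\end{equation}
Define a $1$-cochain on the Rips complex, with values in $R[\Ch/G_1]$, by
\[
\Phi(q,q')=\begin{cases}c(q')G_1-c(q)G_1&\text{if }t(q),t(q')\ge t_0,\\0&\text{otherwise.}\end{cases}
\]
It is a cocycle. This is clear on a triangle all of whose vertices have $t\ge t_0$. If one vertex has $t<t_0$, then all have $t<2t_0$, and $\Phi$ vanishes on each edge by \eqref{eq:step}. Hence the sum of $\Phi$ along a path depends only on its endpoints.

We claim that every $f\in Q$ is joined to $1$ by a path on whose edges $\Phi$ vanishes. By \eqref{eq:step}, $\Phi(q,qs)=0$ if $s\in\Sigma\cap V$. It is also zero if $s\in j(\Sigma_0)$ and one of $q^{-1}\xi,q^{-1}\eta$ lies outside $\Omega$.

Write $g[u]$ for the element that has label $g$ at $u$ and is trivial elsewhere. Then $f=v\,g_1[u_1]\cdots g_m[u_m]$, where $v\in V$ and the basis $\{u_i\}$ is so fine that it separates $f^{-1}\xi$ from $f^{-1}\eta$. We go from $1$ to $v$ using generators of $V$. Suppose we have reached $q=v\,g_1[u_1]\cdots g_{i-1}[u_{i-1}]$. One of the ends $q^{-1}\xi,q^{-1}\eta$, say $\zeta$, lies outside the cone of $u_i$. Choose a frame that starts with $u_i$ and whose cones miss $\zeta$, and an element $v'\in V$ carrying the fixed frame to it. Then
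\[
g_i[u_i]=v'\,j(g_i[1])\,v'^{-1},\qquad v'^{-1}\zeta\notin\Omega .
\]
Spell $v'^{\pm1}$ in $\Sigma_0\cap V$ and $j(g_i[1])$ in $j(\Sigma_0)$. The elements of $j(\Sigma_0)$ fix $v'^{-1}\zeta$, so $\Phi$ vanishes on all these edges. This proves the claim.

Thus $\Phi(1,s)=0$ for all $s\in\Sigma$, whatever $\xi$ and $\eta$ are. Given $s$ and $|u|\ge2t_0$, choose them so that $u(s)=u$. Then \eqref{eq:step} gives $c(1)\,s|_uG_1=c(1)G_1$. Since $G$ acts freely on charts, $s|_u\in G_1$.
\end{proof}

\subsection{Self-similar modules} A \emph{self-similar module} is an $RG$-module $M$ with $R$-linear maps $m\mapsto m|_j$, for $j\in X$, such that $(gm)|_{g(j)}=g|_j\,m|_j$. Iteration defines $m|_w$. Let $L(M)$ be the quotient of the $RQ$-module $R[\Ch]\otimes_{RG}M$ by the relations
\begin{equation}\label{eq:rel}
c\otimes m=\sum_{j\in X}c\iota_j\otimes m|_j .
\end{equation}
Since $\CS$ is directed, we have
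\[
L(M)=\varinjlim_{x}\ \bigoplus_{\ell\in x}R[\ell]\otimes_{RG}M=\varinjlim_kM^{rd^k}.
\]

\begin{lem}\label{lem:module}
Suppose that $L(M)$ is finitely presented over $RQ$. Then $M$ has a finitely generated $RG$-submodule $M'$, closed under the maps $m\mapsto m|_j$, such that each $m\in M$ satisfies $m|_w\in M'$ for all sufficiently long $w$.
\end{lem}

\begin{proof}
Choose a finite set $F\subset M$ such that the elements $c\otimes z$ with $z\in F$ generate $L(M)$. Let $M_k$ be the submodule generated by the $z|_w$ with $z\in F$ and $|w|\le k$, and let $M'=\bigcup_kM_k$. The map $L(M')\to L(M)$ is onto, and it is a direct limit of injections, so it is an isomorphism. In particular, each $m\in M$ has $m|_w\in M'$ for all sufficiently long $w$. It remains to show that $M'=M_k$ for some $k$.

Let $L_0=R[\Ch]\otimes_{RG}M_0$. For $k\ge1$, let $L_k$ be the quotient of $R[\Ch]\otimes_{RG}M_k$ by the relations \eqref{eq:rel} with $m\in M_{k-1}$. Then $L(M)=\varinjlim L_k$. The module $L_0$ is finitely generated and surjects onto $L(M)$. So the kernel of this surjection is finitely generated, and it maps to zero in some $L_k$. Fix this $k$.

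Let $z\in F$ and $w\in X^*$. Choose ends $\xi$ and $\eta$ in the cones of the addresses $1w1$ and $1w2$. If the image of a chart $c$ contains both, let $w(c)$ be the longest common prefix of $c^{-1}\xi$ and $c^{-1}\eta$, and put
\[
\Psi(c\otimes m)=c\iota_{w(c)}\otimes m|_{w(c)}\ \in\ R[\Ch]\otimes_{RG}(M'/M_k).
\]
For all other charts put $\Psi(c\otimes m)=0$. Since $w(cg)=g^{-1}(w(c))$, we have $\Psi(cg\otimes m)=\Psi(c\otimes gm)$.

The map $\Psi$ also respects the relations of $L_k$. If the image of $c$ misses $\xi$ or $\eta$, both sides of \eqref{eq:rel} map to zero. If $w(c)$ begins with $j$, only the $j$-th summand contributes, and it has the same image as $c\otimes m$. If $w(c)$ is empty, no summand contributes, and $\Psi(c\otimes m)=0$ because $m\in M_k$. So $\Psi$ is an $R$-linear map on $L_k$.

Let $c_0$ be the chart of the depth-zero address $1$. Let $a\in V$ exchange the cones of $1w1$ and $2$, and let $b\in V$ exchange those of $1w2$ and $3$. Consider
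\[
y=(a-1)(b-1)(c_0\otimes z)\in L_0 .
\]
In $L(M)$ we may expand $c_0\otimes z$ to depth $|w|+1$. Each summand is then fixed by $a$ or by $b$, and $a$ and $b$ commute. So $y$ vanishes in $L(M)$, and hence in $L_k$. On the other hand, the images of $ac_0$, $bc_0$ and $abc_0$ each miss $\xi$ or $\eta$. Therefore
\[
0=\Psi(y)=c_0\iota_w\otimes z|_w .
\]
As $R[\Ch]$ is free over $RG$, we get $z|_w\in M_k$. Thus $M'=M_k$.
\end{proof}

\subsection{Improving a model} From now on $G<\CA$ is self-similar and $Q=V(\bar G)$.

\begin{prop}\label{prop:improve}
Let $i\ge1$, and let $C$ be a finite algebraic model of $G$ with $\tilde H_0(C)=0$. Suppose that $\tilde H_j(C^\infty)=0$ for $j<i$ and that $H_i(C^\infty)$ is finitely presented over $RQ$. Then $C$ is contained in a finite algebraic model $C'$ with $\tilde H_j(C'^\infty)=0$ for $j\le i$.
\end{prop}

\begin{proof}
We first enlarge $C$ without changing $C^\infty$. Put $C^{(0)}=C$. Given the model $C^{(k)}$, the map $\theta$ is an isomorphism on $H_0$. So we can add free $RG$-generators in positive degrees to get a complex $C^{(k+1)}$, over which $\theta$ extends to a $\phi$-equivariant quasi-isomorphism
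\[
C^{(k+1)}\to (C^{(k)})^{\otimes d}.
\]
This makes $C^{(k+1)}$ a model. The union $B$ of the $C^{(k)}$ is a model in which $\theta$ is a quasi-isomorphism. Each element of $B$ is carried into a tensor power of $C$ by an iterate of $\theta$, so $B^\infty=C^\infty$. Hence $B^{\otimes r}\to C^\infty$ is a quasi-isomorphism. Since $B$ is a retract of $B^{\otimes r}$ over $R$, we get $\tilde H_j(B)=0$ for $j<i$.

Put $M=H_i(B)$. Over $R$, the complex $B$ is homotopy equivalent to the sum of $R$ and a complex of projectives in degrees at least $i$. As $i\ge1$, this gives $H_i(B^{\otimes m})=M^m$ for every $m$. So $\theta$ induces an isomorphism $M\to M^d$. In particular $K$ acts trivially on $M$, which is thus a self-similar $R\bar G$-module, and $H_i(C^\infty)=L(M)$. Let $M'$ be given by Lemma \ref{lem:module}.

Choose cycles $z_1,\dots,z_s\in B_i$ whose classes generate $M'$. Form $D$ from $B$ by adding free generators $e_1,\dots,e_s$ with $\partial e_a=z_a$. As before, the tensor powers $D^{\otimes m}$ have no reduced homology below degree $i$, and $H_i(D^{\otimes m})=(M/M')^m$. Since $M'$ is closed under the maps $m\mapsto m|_j$, each $\theta(z_a)$ bounds in $D^{\otimes d}$. Let $\theta(e_a)$ be a chain with this boundary. Then $D$ is a model, $\tilde H_j(D^\infty)=0$ for $j<i$, and
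\[
H_i(D^\infty)=\varinjlim_k(M/M')^{rd^k}=0 .
\]

Finally we pass to a finite submodel. If a generator was added in $C^{(k)}$, its boundary involves finitely many generators of $C^{(k)}$ of lower degree. Its image under $\theta$ involves finitely many generators of $C^{(k-1)}$ of no greater degree. By induction on $k$ plus the degree, each generator of $B$ lies in a finite submodel containing $C$. Take a finite submodel of $B$ that contains $C$ and all generators of $B$ occurring in the $z_a$ and the $\theta(e_a)$. Adding the $e_a$ gives a finite model $C'\subset D$. Each element of $D$ is carried into a tensor power of $C'$ by an iterate of $\theta$, so $C'^\infty=D^\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}} Write $\FB=\FB(G)$ and $N=\Map_c(\CC)$, so that $\FB/N=Q$ by Proposition \ref{prop:ses}. The group $\FB(1)$ is finitely generated and contains $N$, which settles the case $n=1$. Since $\FB(1)/N=V$ is finitely presented, $N$ is finitely normally generated in $\FB$.

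Let $n\ge2$, and suppose that one of $\FB$ and $Q$ is of type $FP_n(R)$. Type $FP_2(R)$ passes to quotients by finitely normally generated subgroups, so in either case $Q$ is of type $FP_2(R)$. By Lemma \ref{lem:fg}, $Q=V(G_1)$ for a finitely generated self-similar $G_1<\bar G$.

Lift the generators of $G_1$ to $G$. Each first-level state of a lift is a word in the lifts times an element of $K$. Adjoin these finitely many elements of $K$ together with their states, of which there are also finitely many. We obtain a finitely generated self-similar $G'<G$ with image $G_1$. The group $\FB(G')$ contains $N$ and surjects onto $Q$, so it equals $\FB$. \emph{We may therefore assume that $G$ is finitely generated.}

Let $E$ be a Cayley graph of $G$ for a finite generating set. Since $E^d$ is connected, $\theta$ extends equivariantly from the vertices over the edges, and $E$ becomes a finite cellular model. Its chain complex is a finite algebraic model with $\tilde H_0=0$.

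Starting from this model, apply Corollary \ref{cor:both}, Lemma \ref{lem:schanuel} and Proposition \ref{prop:improve} for $i=1,\dots,n-2$ in turn. At each step $H_i(C^\infty)$ is finitely presented over $R\FB$ or over $RQ$. It is then finitely presented over $RQ$ in both cases, because $N$ acts trivially on it. We arrive at a finite model $C$ with $\tilde H_j(C^\infty)=0$ for $j\le n-2$.

By Corollary \ref{cor:both} and Lemma \ref{lem:schanuel}, each of $\FB$ and $Q$ is of type $FP_n(R)$ exactly when $H_{n-1}(C^\infty)$ is finitely generated over its group ring. These two conditions coincide, since $\FB$ acts through $Q$. So both groups are of type $FP_n(R)$.

It remains to compare finite presentability. If either group is finitely presented, it is of type $FP_2(\BZ)$, and we may again assume that $G$ is finitely generated. Let $E$ be as above. Then $\bar E=K\backslash E$ is a finite cellular model of $\bar G$, and there is a map $E^\infty\to\bar E^\infty$ that is equivariant for $\FB\to Q$. On fundamental groups it is the direct limit of the maps
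\[
\pi_1(E)^{rd^k}\to\pi_1(\bar E)^{rd^k}.
\]
These are injective, as $E\to\bar E$ is a covering. A loop in $\bar E$ lifts to a path from $1$ to some $g\in K$, and the $k$-th iterate of $\theta$ turns this path into a loop as soon as $\phi^k(g)=1$. So the limit map is an isomorphism.

Thus the surjection $\FB_E\to Q_{\bar E}$ identifies the kernels of the two extensions \eqref{eq:borel}. One kernel is finitely normally generated if and only if the other is. Both $\FB_E$ and $Q_{\bar E}$ are finitely presented by Theorem \ref{thm:morse}, so $\FB$ is finitely presented if and only if $Q$ is. Together with the case $R=\BZ$ above, this proves the statement for type $F_n$. \qed

\begin{remark}
The product structure of our models uses that labels on disjoint cones can be chosen independently. We do not know whether $\Gamma$ and $\Gamma/\Map_c(\CC)$ have the same finiteness properties for every group $\Gamma$ between $\FB(1)$ and $\FB(\CA)$, including those not of the form $\FB(G)$.
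\end{remark}

\begin{thebibliography}{WWZZ25}

\bibitem[AAC+22]{AAC} J. Aramayona, J. Aroca, M. Cumplido, R. Skipper and X. Wu, \emph{Block mapping class groups and their finiteness properties}, arXiv:2207.06671.

\bibitem[ABF+21]{ABF} J. Aramayona, K.-U. Bux, J. Flechsig, N. Petrosyan and X. Wu, \emph{Asymptotic mapping class groups of Cantor manifolds and their finiteness properties}, with an appendix by O. Randal-Williams, arXiv:2110.05318.

\bibitem[BHM24]{BHM} J. Belk, J. Hyde and F. Matucci, \emph{Finite germ extensions}, arXiv:2407.03149.

\bibitem[BM16]{BM} J. Belk and F. Matucci, \emph{R\"over's simple group is of type $F_\infty$}, Publ. Mat. 60 (2016).

\bibitem[Bi81]{Bi} R. Bieri, \emph{Homological dimension of discrete groups}, 2nd ed., Queen Mary College Mathematics Notes, 1981.

\bibitem[BS78]{BS} R. Bieri and R. Strebel, \emph{Almost finitely presented soluble groups}, Comment. Math. Helv. 53 (1978).

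\bibitem[BK72]{BK} A. K. Bousfield and D. M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem[Br87]{Br} K. S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra 44 (1987), 45--75.

\bibitem[FM12]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[FK04]{FK04} L. Funar and C. Kapoudjian, \emph{On a universal mapping class group of genus zero}, Geom. Funct. Anal. 14 (2004), 965--1012.

\bibitem[Ge08]{Ge} R. Geoghegan, \emph{Topological methods in group theory}, Graduate Texts in Math. 243, Springer, 2008.

\bibitem[HV17]{HV} A. Hatcher and K. Vogtmann, \emph{Tethers and homology stability for surfaces}, Algebr. Geom. Topol. 17 (2017).

\bibitem[HW10]{HW} A. Hatcher and N. Wahl, \emph{Stabilization for mapping class groups of 3-manifolds}, Duke Math. J. 155 (2010), 205--269.

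\bibitem[Ne04]{Ne04} V. Nekrashevych, \emph{Cuntz--Pimsner algebras of group actions}, J. Operator Theory 52 (2004).

\bibitem[Ne14]{Ne14} V. Nekrashevych, \emph{Combinatorial models of expanding dynamical systems}, Ergodic Theory Dynam. Systems 34 (2014).

\bibitem[Ne18]{Ne18} V. Nekrashevych, \emph{Finitely presented groups associated with expanding maps}, in: Geometric and cohomological group theory, London Math. Soc. Lecture Note Ser. 444, 2018.

\bibitem[SWZ19]{SWZ} R. Skipper, S. Witzel and M. C. B. Zaremsky, \emph{Simple groups separated by finiteness properties}, Invent. Math. 215 (2019).

\bibitem[SW21]{SW} R. Skipper and X. Wu, \emph{Finiteness properties for relatives of braided Higman--Thompson groups}, arXiv:2103.14589.

\bibitem[SZ17]{SZ1} R. Skipper and M. C. B. Zaremsky, \emph{Almost-automorphisms of trees, cloning systems and finiteness properties}, arXiv:1709.06524.

\bibitem[SZ21]{SZ2} R. Skipper and M. C. B. Zaremsky, \emph{Braiding groups of automorphisms and almost-automorphisms of trees}, arXiv:2109.13389.

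\bibitem[St92]{St} M. Stein, \emph{Groups of piecewise linear homeomorphisms}, Trans. Amer. Math. Soc. 332 (1992), 477--514.

\bibitem[WWZZ25]{WWZZ} F. Wu, X. Wu, M. Zhao and Z. Zhou, \emph{Embedding groups into boundedly acyclic groups}, J. Lond. Math. Soc. (2025).

\end{thebibliography}

\end{document}
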